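\documentclass[a4paper]{siamltex}
\usepackage{amssymb,amsmath}

\newtheorem{remark}[theorem]{{\it Remark }\rm }
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Yad}{\mathcal Y_{\rm ad}}
\newcommand{\Rem}{\mathcal R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Existence of Smooth Solutions to the Dirichlet Problem for Biharmonic Maps into Nonpositively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We minimize the $L^2$ norm of the tension field among maps from a compact Riemannian manifold with boundary into a closed manifold of nonpositive sectional curvature. The boundary values, the normal derivative, and the homotopy class are prescribed. Neither the dimension nor the size of the data is restricted. Maps of finite cost may be discontinuous, and the tension field cannot be linearized in $L^2$ at such maps. We show that a minimizer exists all the same, and that every local minimizer is smooth up to the boundary. In particular, the Dirichlet problem for intrinsic biharmonic maps has a smooth solution in every relative homotopy class.
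\end{abstract}

\section{Introduction}
This paper is devoted to the variational problem
\begin{equation}\label{P}\tag{P}
\inf_{y} J(y):=\frac12\int_\Omega|\tau(y)|^2,
\end{equation}
where $\tau(y)=\operatorname{trace}\nabla dy$ is the tension field of a map $y:\Omega\to N$ subject to
\begin{equation}\label{BC}
y=y_0\ \text{ and }\ \partial_\nu y=\partial_\nu y_0\ \text{ on }\Gamma,\qquad y\text{ is homotopic to }y_0\text{ relative to }\Gamma .
\end{equation}
Here, $\Omega$ is a compact Riemannian manifold of dimension $n\ge2$ with boundary $\Gamma$, $N$ is a closed manifold of nonpositive sectional curvature, and $y_0$ is a smooth map. The critical points of $J$ are the (intrinsic) biharmonic maps. They solve the fourth-order system
\begin{equation}\label{EL}
\Delta\tau(y)+\sum_{i=1}^nR\big(\tau(y),dy(e_i)\big)dy(e_i)=0,
\end{equation}
where $R$ is the curvature tensor of $N$ and $\{e_i\}$ is an orthonormal frame. We stress that $n$ is arbitrary, and that no smallness, symmetry, or convexity is required of $y_0$ or $\Omega$.

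For such targets, every homotopy class contains a smooth harmonic map. This is due to Eells and Sampson \cite{ES} for closed domains and to Hamilton \cite{Ham} for the Dirichlet problem. Eells and Lemaire \cite{EL} proposed the corresponding existence question for energies of higher order. On closed domains, every biharmonic map into $N$ is harmonic \cite{Jiang}; see \cite{NUG} for complete domains and \cite{Lamm} for the heat flow on closed domains with $n\le4$. With a boundary the situation is different, because \eqref{BC} excludes harmonic maps for all but one choice of the normal derivative.

Most of the known theory concerns other functionals. For the extrinsic energy $\int|\Delta y|^2$, which depends on an embedding of $N$, minimizers exist in $H^2$. Their regularity theory starts with \cite{CWY}; boundary regularity is studied in \cite{Alt,GLW,Maz}, and interior singularities occur for $n\ge5$. For the energy $\int|\nabla dy|^2$, minimizers were constructed by Moser \cite{Moser}, and Scheven \cite{Sch} bounded the dimension of the interior singular set of $H^2$ minimizers by $n-5$. Intrinsic biharmonic maps of small energy from the four-dimensional ball into spheres are treated in \cite{LL}. The functional $J$ is supercritical for $n\ge5$, and it does not control the $H^2$ norm. To our knowledge, it has been open in these dimensions whether \eqref{BC}--\eqref{EL} has a smooth solution for arbitrary data, even if $N$ is hyperbolic. We prove two facts, valid for every $n$: first, \eqref{P} has a global solution among the $H^1$ maps with tension field in $L^2$; second, each local solution in this class is smooth up to $\Gamma$ and satisfies \eqref{EL}.

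Our approach comes from optimal control. Casas and Wachsmuth \cite{CW} proved that $L^2$ optimal controls of monotone semilinear equations are bounded, although the control-to-state map is not differentiable in $L^2$. They localize the problem, add a constraint $|u|\le M$ under which optimality conditions are available, and then use estimates for the state and the adjoint state which do not see the nonlinearity. We carry over this scheme, regarding $u=\tau(y)$ as the control. The sign of the curvature takes the place of monotonicity. From \cite{CW} we also take the idea of testing an equation with its own nonlinearity; see Theorem \ref{T:approx}. The convexity of the distance between two maps is used as in \cite{JK,SY}.

The Neumann condition in \eqref{BC} is a state constraint, which has no counterpart in \cite{CW}. We penalize it, and the main work is a boundary estimate that is uniform in the penalty parameter. It combines two inner variations. The radial one is a covariant, weighted form of the computation behind the monotonicity formula of \cite{CWY}. The normal one is a Rellich identity; variations of this type were used to exclude boundary tangent maps in \cite{HL,Maz}.

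The paper is organized in two parts. In Section \ref{S2.1} we analyze the equation $\tau(y)=u$, and Section \ref{S2.2} illustrates the difficulties of the $L^2$ setting. The penalized problems are solved in Section \ref{S2.3}. Section \ref{S3} opens with the main result, Theorem \ref{T:main}. The boundary estimate is established in Section \ref{S3.1}, existence in Section \ref{S3.2}, and the regularity of local solutions in Section \ref{S3.3}.

\section{The tension field as a distributed control}

\subsection{Analysis of the state equation}\label{S2.1}
The following hypotheses are in force in the whole paper.

{\bfseries (A1)} $\Omega$ is a smooth, compact, connected Riemannian manifold of dimension $n\ge2$ with boundary $\emptyset\ne\Gamma\subset\Omega$ and outer unit normal $\nu$.

{\bfseries (A2)} $N$ is a smooth, compact, connected Riemannian manifold without boundary, and $\ip{R(X,Y)Y}{X}\le0$ for all tangent vectors $X,Y$.

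{\bfseries (A3)} $y_0\in C^\infty(\Omega,N)$.

We fix an exponent $p\in(n,\infty)$ and an isometric embedding $N\subset\R^\ell$, with second fundamental form $A$ and orthogonal projections $\Pi(y)$ onto $T_yN$. Thus $\Delta y=\tau(y)+A(y)(dy,dy)$. On vector fields along $y$, the symbols $\nabla$ and $\Delta$ are covariant unless otherwise stated. We write $dy_i=dy(e_i)$ and sum over repeated indices. Let $\delta\in C^\infty(\Omega)$ be positive in $\Omega\setminus\Gamma$ and equal to the distance to $\Gamma$ in a collar $\{\delta\le\delta_0\}=\Gamma\times[0,\delta_0]$, whose points are written $(x',\delta)$.

Let $\tilde y_0:\tilde\Omega\to\tilde N$ be a lift of $y_0$ to the universal coverings. Every map $y\in H^1(\Omega,N)$ below is given together with a lift $\tilde y\in H^1_{\rm loc}(\tilde\Omega,\tilde N)$ having the same equivariance as $\tilde y_0$. If $d$ is the distance of $\tilde N$, then $d(y_1,y_2):=d(\tilde y_1,\tilde y_2)$ is a function on $\Omega$. We denote by $\Y$ the set of these maps for which $d(y,y_0)\in H_0^1(\Omega)$ and there is an $L^2$ field $\tau(y)$ along $y$ with
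\begin{equation}\label{weak}
\int_\Omega\ip{dy}{\nabla Y}+\ip{\tau(y)}{Y}=0\quad\text{for all fields }Y\in H^1_0\cap L^\infty\text{ along }y .
\end{equation}
The set $\Y^p=\Y\cap W^{2,p}(\Omega,\R^\ell)$ consists of the $W^{2,p}$ maps which are homotopic to $y_0$ relative to $\Gamma$. Problem \eqref{P} is posed on
\[
\Yad=\big\{y\in\Y:\ t^{-1}(y-y_0)(\cdot,t)\to0\text{ as distributions on }\Gamma\text{ when }t\searrow0\big\}.
\]
The smooth elements of $\Yad$ are exactly the smooth maps satisfying \eqref{BC}.

For $s>0$ we set $d_s=(d^2+s^2)^{1/2}$. We recall some consequences of {\bfseries (A2)} and the second variation formula; cf.\ \cite{JK,SY}. On $\tilde N\times\tilde N$, the function $d$ is convex, $d^2$ is smooth, and the Hessian of $\frac12d^2$ in the direction $(X_1,X_2)$ lies between $(|X_1|-|X_2|)^2$ and $C(1+d)(|X_1|^2+|X_2|^2)$. Hence $d_s$ is smooth and convex, its Hessian is bounded, and its partial gradients satisfy $|\nabla_1d_s|=|\nabla_2d_s|=d/d_s\le1$.

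\begin{lemma}\label{L:dist}
For $y_1,y_2\in\Y$ and $s>0$ we have, in the weak sense,
\[
\Delta\, d_s(y_1,y_2)\ge\ip{\nabla_1d_s}{\tau(y_1)}+\ip{\nabla_2d_s}{\tau(y_2)} .
\]
In particular, $-\Delta\, d(y_1,y_2)\le|\tau(y_1)|+|\tau(y_2)|$.
\end{lemma}
\begin{proof}
Let $\zeta\ge0$ be a test function. Take $Y=\zeta\nabla_jd_s(y_1,y_2)$ in the equation \eqref{weak} for $y_j$, add the two identities, and drop the Hessian of $d_s$, which is nonnegative. The second claim follows as $s\to0$.
\end{proof}

\begin{theorem}\label{T:state}
There is a constant $C$ such that, for all $y\in\Y^p$ and $u=\tau(y)$,
\begin{align}
\|dy\|_{L^2(\Omega)}&\le C\big(1+\|u\|_{L^2(\Omega)}\big),\label{H1}\\
\|d(y,y_0)\|_{L^\infty(\Omega)}+\|dy\|_{L^\infty(\Omega)}&\le C\big(1+\|u\|_{L^p(\Omega)}\big).\label{Lip}
\end{align}
For every $M$, the set $\{y\in\Y^p:|\tau(y)|\le M\}$ is weakly sequentially compact in $W^{2,p}$.
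\end{theorem}
\begin{proof}
Put $\rho=d(y,y_0)$ and $f=|u|+|\tau(y_0)|$, and let $z\in H_0^1(\Omega)$ solve $-\Delta z=f$. Lemma \ref{L:dist} gives $\rho\le z$, and so $|\partial_\nu y-\partial_\nu y_0|\le|\partial_\nu z|$ on $\Gamma$. Therefore $\sup_\Omega\rho$ and $\sup_\Gamma|dy|$ are bounded by $C(1+\|u\|_{L^p})$. Integrating the inequality $\frac12\Delta\rho^2\ge(|dy|-|dy_0|)^2-\rho f$ over $\Omega$, we obtain \eqref{H1}.

Bochner's formula and {\bfseries (A2)} yield
\begin{equation}\label{Boch}
\dv\Big(\tfrac12\nabla|dy|^2-\ip{u}{dy_i}e_i\Big)\ge|\nabla dy|^2-|u|^2-C|dy|^2 .
\end{equation}
By approximation, this holds weakly for $y\in W^{2,p}$. The weak maximum principle \cite[Theorem 8.16]{GT}, applied to $|dy|^2$, shows that $S=\|dy\|_{L^\infty}$ satisfies
\[
S^2\le C\big(1+\|u\|_{L^p}^2+S\|u\|_{L^p}+\|dy\|_{L^p}^2\big).
\]
Since $\|dy\|_{L^p}\le S^{1-2/p}\|dy\|_{L^2}^{2/p}$, Young's inequality and \eqref{H1} give \eqref{Lip}. If $|u|\le M$, it follows that $\Delta y$ is uniformly bounded. The last claim is then a consequence of linear elliptic theory and the compactness of $W^{2,p}\subset C^1$.
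\end{proof}

The linearization of $\tau$ is the Jacobi operator $L_yY=\Delta Y+R(Y,dy_i)dy_i$. More precisely, let $y\in\Y^p$ and let $V_y$ be the space of $W^{2,p}$ fields along $y$ that vanish on $\Gamma$. For $Y\in V_y$, let $T_y(Y)$ be the parallel transport of $\tau(\exp_yY)$ back to $y$ along the geodesics $t\mapsto\exp_y(tY)$. This expression is linear in the second derivatives and quadratic in the first derivatives of $(y,Y)$, with smooth coefficients. As $p>n$, the map $T_y:V_y\to L^p$ is of class $C^1$. Moreover, $T_y'(0)=L_y$ and $|T_y(Y)|=|\tau(\exp_yY)|$.

\begin{lemma}\label{L:lin}
Let $y\in\Y^p$, and let $h\in L^p(\Omega)$ and $b\in W^{1-1/p,p}(\Gamma)$ be fields along $y$. Let $Q$ be a bounded field of nonnegative symmetric endomorphisms. Then the problem $L_y\varphi-Q\varphi=h$ in $\Omega$, $\varphi=b$ on $\Gamma$, has a unique solution $\varphi\in W^{1,p}$. It belongs to $V_y$ if $b=0$, and $\Delta|\varphi|\ge-|h|$ holds weakly. Regarded as a function with values in $\R^\ell$, it satisfies
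\begin{equation}\label{extr}
\begin{gathered}
\Delta\varphi=\dv F_1+F_0+Q\varphi+h,\\
|F_1|\le C|dy||\varphi|,\qquad|F_0|\le C\big(|dy|^2+|\tau(y)|\big)|\varphi|,
\end{gathered}
\end{equation}
where $F_0,F_1$ are polynomials in $dy,\tau(y),\varphi$ with coefficients smooth in $(x,y)$.
\end{lemma}
\begin{proof}
By {\bfseries (A2)}, the quadratic form of $-L_y+Q$ is at least $\int_\Omega|\nabla\varphi|^2$. Hence there is a unique $H^1$ solution. Testing with $\zeta\varphi(|\varphi|^2+s^2)^{-1/2}$, $\zeta\ge0$, and letting $s\to0$, we get $\Delta|\varphi|\ge-|h|$. Thus $\varphi$ is bounded. For a test function $\psi$ with values in $\R^\ell$, the difference $L_y(\Pi(y)\psi)-\Pi(y)\Delta\psi$ is linear in $\nabla\psi$ and $\psi$, with coefficients of size $|dy|$ and $|dy|^2+|\tau(y)|$, respectively. This gives \eqref{extr}. The $L^p$ theory of the Laplacian now yields $\varphi\in W^{1,p}$, then $\dv F_1\in L^p$, and finally $\varphi\in W^{2,p}$ if $b=0$.
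\end{proof}

A field along a map cannot be truncated without moving the map. The next theorem is our substitute for the truncation of an $L^2$ control.

\begin{theorem}\label{T:approx}
For every $y\in\Yad$ there is a sequence $\{y_k\}_{k=1}^\infty\subset\Y^p$ such that $|\tau(y_k)|\le k$, $J(y_k)\le J(y)$, $d(y_k,y)\to0$ in $L^2(\Omega)$, and $\partial_\nu y_k\to\partial_\nu y_0$ in $L^2(\Gamma)$.
\end{theorem}
\begin{proof}
Consider the set of $t\ge0$ for which
\[
\tau(\hat y)=t\,\nabla_1d_1(\hat y,y)
\]
has a solution $\hat y\in\Y^p$. It contains $0$, since by Hamilton's theorem \cite{Ham} there is a smooth harmonic map homotopic to $y_0$ relative to $\Gamma$. It is closed by Theorem \ref{T:state}. It is open by the implicit function theorem and Lemma \ref{L:lin}: the Hessian of $d_1$ is continuous, bounded, and nonnegative, so the right-hand side is $C^1$ with values in $L^p$ and the linearization has the form $L_{\hat y}-Q$. Hence we can take a solution $y_k$ for $t=k$.

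Put $\rho_k=d(y_k,y)$ and $f_k(s)=ks(1+s^2)^{-1/2}$. Then $|\tau(y_k)|=f_k(\rho_k)$. Letting $s\to0$ in Lemma \ref{L:dist}, we find $-\Delta\rho_k+f_k(\rho_k)\le|\tau(y)|$. Since $f_k$ is increasing, $\rho_k\le z_k$, where $z_k\in H^2(\Omega)\cap H_0^1(\Omega)$ solves
\[
-\Delta z_k+f_k(z_k)=|\tau(y)| .
\]
Testing with $f_k(z_k)$ gives $\|f_k(z_k)\|_{L^2}\le\|\tau(y)\|_{L^2}$, whence $J(y_k)\le J(y)$. The same bound shows that $\{z_k\}$ is bounded in $H^2(\Omega)$ and tends to zero in measure. Consequently, $z_k\to0$ in $L^2(\Omega)$ and $\partial_\nu z_k\to0$ in $L^2(\Gamma)$. Finally, we divide the inequality $|y_k-y|(\cdot,t)\le z_k(\cdot,t)$ by $t$ and let $t\searrow0$. As $y\in\Yad$, we obtain $|\partial_\nu y_k-\partial_\nu y_0|\le|\partial_\nu z_k|$.
\end{proof}

\subsection{Example}\label{S2.2}
Let $\Omega$ be the closed unit ball of $\R^n$, $n\ge5$. Let $N$ have curvature $-1$, let $c$ be a closed unit speed geodesic in $N$, and take $y_0\equiv c(0)$. Choose a function $v$ that is smooth away from $0$, vanishes near $\Gamma$, and equals $|x|^{-s}$ near $0$, where $\frac{n-4}4\le s<\frac{n-4}2$. Then $v\in H^2(\Omega)$, and $y=c\circ v$ belongs to $\Yad$ with $\tau(y)=(\Delta v)\,c'(v)$. However, $y$ is discontinuous and $|dy|^2\notin L^2(\Omega)$. If $e$ is a parallel unit normal field along $c:\R\to N$ and $\zeta$ is a test function with $\zeta(0)\ne0$, then
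\[
L_y\big(\zeta e(v)\big)=\big(\Delta\zeta-|\nabla v|^2\zeta\big)e(v)\notin L^2(\Omega).
\]
So the usual derivation of \eqref{EL} is not available on $\Yad$.

\subsection{Penalized problems have optimal controls in $L^\infty$}\label{S2.3}
We fix $\bar y\in\Yad$ and $\beta\ge0$; they will serve to localize \eqref{P}. For $\lambda\ge1$ we define
\[
\Theta(y)=\int_\Omega\big(d_1(y,\bar y)-1\big),\qquad
J_\lambda(y)=J(y)+\beta\Theta(y)+\frac\lambda2\int_\Gamma|\partial_\nu y-\partial_\nu y_0|^2 .
\]
For $M\ge\|\tau(y_0)\|_{L^\infty}$ we consider the problem
\begin{equation}\label{PM}\tag{P${}_{\lambda,M}$}
\min J_\lambda(y)\quad\text{subject to }y\in\Y^p\text{ and }|\tau(y)|\le M\text{ a.e.\ in }\Omega .
\end{equation}
It has a solution by Theorem \ref{T:state}. We denote by $P_M$ the projection onto the ball of radius $M$ in each tangent space.

\begin{lemma}\label{L:opt}
Let $y_M$ solve \eqref{PM}, and let $\varphi_M\in W^{1,p}$ be the solution of
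\[
L_{y_M}\varphi_M=-\beta\nabla_1d_1(y_M,\bar y)\ \text{ in }\Omega,\qquad\varphi_M=-\lambda(\partial_\nu y_M-\partial_\nu y_0)\ \text{ on }\Gamma .
\]
Then $u_M=\tau(y_M)$ satisfies $u_M=P_M(\varphi_M)$.
\end{lemma}
\begin{proof}
Let $v$ be a field along $y_M$ with $|v|\le M$. By Lemma \ref{L:lin} and the inverse function theorem, there is a $C^1$ curve $Y_t$ in $V_{y_M}$ with $Y_0=0$ and $T_{y_M}(Y_t)=u_M+t(v-u_M)$ for small $t\ge0$. The maps $\exp_{y_M}Y_t$ are feasible. The field $Y=\partial_tY_t|_{t=0}$ solves $L_{y_M}Y=v-u_M$. Differentiating $J_\lambda$ and using Green's formula, we get
\[
0\le\int_\Omega\ip{u_M}{v-u_M}-\int_\Omega\ip{L_{y_M}\varphi_M}{Y}-\int_\Gamma\ip{\varphi_M}{\nabla_\nu Y}=\int_\Omega\ip{u_M-\varphi_M}{v-u_M}.
\]
This variational inequality is the projection formula.
\end{proof}

\begin{theorem}\label{T:pen}
For every $\lambda\ge1$ there is $y_\lambda\in\Y^p\cap W^{4,p}$ such that
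\begin{equation}\label{min}
J_\lambda(y_\lambda)\le J(y)+\beta\Theta(y)\qquad\forall y\in\Yad .
\end{equation}
Moreover, $u_\lambda=\tau(y_\lambda)$ and $w_\lambda=\partial_\nu y_\lambda-\partial_\nu y_0$ satisfy
\begin{equation}\label{sys}
L_{y_\lambda}u_\lambda=h_\lambda:=-\beta\nabla_1d_1(y_\lambda,\bar y)\ \text{ in }\Omega,\qquad u_\lambda=-\lambda w_\lambda\ \text{ on }\Gamma .
\end{equation}
\end{theorem}
\begin{proof}
Since $J_\lambda(y_M)\le J_\lambda(y_0)$, the controls $u_M$ are bounded in $L^2(\Omega)$. We have $\Delta|\varphi_M|\ge-\beta$ and $|u_M|\le|\varphi_M|$. The maximum principle and \eqref{Lip} give
\[
\|\varphi_M\|_{L^\infty}\le C_\lambda\big(1+\|u_M\|_{L^p}\big)\le C_\lambda'\big(1+\|\varphi_M\|_{L^\infty}^{1-2/p}\big)
\]
with constants independent of $M$. Hence there is $M_\lambda\ge\|\tau(y_0)\|_{L^\infty}$ such that $|\varphi_M|\le M_\lambda$ for all $M$. Let $y_\lambda$ be a solution for $M=M_\lambda$. Its control equals its adjoint state, which is \eqref{sys}.

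For $M\ge M_\lambda$ we have $|u_M|\le M_\lambda$, and so $J_\lambda(y_\lambda)\le J_\lambda(y_M)$. Thus $y_\lambda$ minimizes $J_\lambda$ among all elements of $\Y^p$ with bounded tension field. Comparing with the maps of Theorem \ref{T:approx}, we obtain \eqref{min}.

Finally, $u_\lambda\in W^{1,p}$ implies $y_\lambda\in W^{3,p}$ and $w_\lambda\in W^{2-1/p,p}(\Gamma)$. Then \eqref{extr} gives $u_\lambda\in W^{2,p}$, and hence $y_\lambda\in W^{4,p}$.
\end{proof}

\section{The problem with both boundary conditions}\label{S3}
We call $\bar y\in\Yad$ a local solution of \eqref{P} if there is $\varrho>0$ such that $J(\bar y)\le J(y)$ for all $y\in\Yad$ with $\|d(y,\bar y)\|_{L^2(\Omega)}\le\varrho$. The rest of the paper is the proof of the following result.

\begin{theorem}\label{T:main}
Under {\bfseries (A1)}--{\bfseries (A3)}, problem \eqref{P} has a global solution in $\Yad$. Every local solution is of class $C^\infty$ up to the boundary and satisfies \eqref{BC} and \eqref{EL}.
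\end{theorem}

\subsection{Analysis at the boundary}\label{S3.1}
Our goal here is the following estimate. Its proof comes after four lemmas.

\begin{theorem}\label{T:unif}
There exist $\gamma\in(0,1)$ and $C$, independent of $\lambda\ge1$, such that
\begin{equation}\label{pointwise}
\|\nabla dy_\lambda\|_{L^2(\Omega)}\le C,\qquad|dy_\lambda|\le C\delta^{\gamma-1},\qquad|u_\lambda|\le C\delta^{\gamma-2}.
\end{equation}
\end{theorem}

We drop the index $\lambda$ in this subsection. By \eqref{min} with $y=y_0$ and by \eqref{H1},
\begin{equation}\label{basic}
\|u\|_{L^2(\Omega)}+\|dy\|_{L^2(\Omega)}+\sqrt\lambda\,\|w\|_{L^2(\Gamma)}\le C .
\end{equation}
We will use only \eqref{basic}, the system \eqref{sys} with $|h|\le\beta$, the condition $y=y_0$ on $\Gamma$, and the regularity $y\in C^3$, $u\in C^1\cap H^2$. All of these persist if $\Omega$ is multiplied by a flat torus and the maps are extended trivially. Therefore we may assume that $n\ge6$.

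On $\Gamma$ we have $dy(X)=dy_0(X)+\ip X\nu w$. Differentiating along $\Gamma$, we find for unit vectors $e,e'$ tangent to $\Gamma$
\begin{equation}\label{bdry}
\begin{gathered}
\nabla dy(e,\nu)=\nabla_ew+O(1),\qquad\nabla dy(e,e')=O(1+|w|),\\
\nabla dy(\nu,\nu)=u+O(1+|w|).
\end{gathered}
\end{equation}
Hence the normal component of the vector field in \eqref{Boch} is $\dv_\Gamma\ip{w}{dy_0}+O(1+|dy|^2)$. We multiply \eqref{Boch} by a weight $\psi\ge0$ and integrate by parts, in $\Omega$ and on $\Gamma$, to get
\begin{multline}\label{wBoch}
\int_\Omega\psi|\nabla dy|^2\le\int_\Omega\psi|u|^2+C\int_\Omega\big(\psi|dy|^2+|\nabla\psi||dy||\nabla dy|\big)\\
+C\int_\Gamma\big(\psi(1+|dy|^2)+|\nabla\psi|(1+|dy|)\big).
\end{multline}
The choice $\psi=1$ proves the first bound in \eqref{pointwise}.

Next, fix $x_0\in\Gamma$. Near $x_0$ we use coordinates $x=(x',x_n)$, where $x'$ are normal coordinates of $\Gamma$ centered at $x_0$ and $x_n=\delta$. Let $r_0>0$ be small and independent of $x_0$. Let $r$ be a smooth nondecreasing function of $|x|$ which equals $|x|$ for $|x|\le r_0$ and is constant for $|x|\ge2r_0$; we extend it to $\Omega$ by this constant. Let $Z$ be the field $x_i\partial_i$, cut off between $|x|=r_0$ and $|x|=2r_0$. Then $Z$ is tangent to $\Gamma$, $\partial_\nu r=0$ on $\Gamma\setminus\{x_0\}$, and on all of $\Omega\setminus\{x_0\}$
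\begin{equation}\label{geom}
\begin{gathered}
Z=r\nabla r+O(r^2),\qquad\nabla Z={\rm Id}+O(r),\qquad\nabla^2Z=O(1),\\
|\nabla r|^2=1+O(r),\qquad r\Delta r=n-1+O(r),\qquad r\nabla^2r=O(1),\\
\delta=O(r),\qquad|\nabla\delta|^2=1+O(r),\qquad\ip{\nabla r}{\nabla\delta}=\delta/r+O(r).
\end{gathered}
\end{equation}
For $\varepsilon\in(0,\frac12]$, to be chosen at the end, we set $a=n-4+\varepsilon$ and
\[
m=|\nabla dy|+\frac{|dy|}r,\qquad E=1+\int_\Omega r^{-a}m^2+\int_\Gamma\big(r^{1-a}|u|^2+r^{-a-1}|dy|^2\big).
\]
From now on, constants are independent of $\lambda$, $x_0$, and $\varepsilon$. The integrals $\int_\Omega r^{-a-2}$ and $\int_\Gamma r^{-a-1}$ are bounded, so $E$ is finite. In each integration by parts below, the vector field involved is $O(r^{-a-1})$ in $\Omega$, or $O(r^{-a})$ on $\Gamma$, for fixed $\lambda$. Hence the point $x_0$ gives no contribution.

We write $\Rem$ for any quantity such that, for every $\kappa>0$, $|\Rem|\le\kappa E+C_\kappa$. Constants are of this type, and so is $(E|\Rem|)^{1/2}$. Splitting the domain of integration at $r=\kappa$ and using the unweighted bounds already obtained, we see that $\int_\Omega r^{1-a}m^2$ and $\int_\Gamma r^{-a}|dy|^2$ are of type $\Rem$. With the Cauchy--Schwarz inequality, it follows that
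\begin{equation}\label{negl}
\begin{gathered}
\int_\Omega\big(r^{1-a}m^2+r^{-a-1}m\big)=\Rem,\\
\int_\Gamma\big(r^{-a}|dy|^2+r^{-a-1}(1+|dy|)+r^{-a}|u|+r^{1-a}|u||dy|\big)=\Rem .
\end{gathered}
\end{equation}

\begin{lemma}\label{L:max}
Let $u^*(x')=\sup_{0\le t\le\delta_0}|u(x',t)|$. Then
\begin{align}
\int_\Gamma r^{1-a}(u^*)^2+\int_\Omega r^{-a}|u|^2&\le C\Big(1+\int_\Gamma r^{1-a}|u|^2\Big),\label{maxf}\\
\int_\Omega\delta\,r^{1-a}|\nabla u|^2&\le CE.\label{sqf}
\end{align}
\end{lemma}
\begin{proof}
As $\Delta|u|\ge-\beta$, the function $|u|$ exceeds the harmonic extension of $|u|_{|\Gamma}$ by at most a constant. The Poisson kernel of $\Omega$ is bounded by $C\delta(x)\operatorname{dist}(x,\xi)^{-n}$. Hence $u^*\le C(1+\mathcal M|u|)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator of $\Gamma$, and $|u|\le C(1+\|u\|_{L^1(\Gamma)})$ outside the collar. Since $0<a-1\le n-4$, the function $r^{1-a}$ is an $A_2$ weight on $\Gamma$, uniformly in $x_0$ and $\varepsilon$. By Muckenhoupt's theorem \cite[Chapter V]{Stein}, $\mathcal M$ is bounded in $L^2(\Gamma,r^{1-a})$. Together with $\int_0^{\delta_0}r(x',t)^{-a}\,{\rm d}t\le Cr(x',0)^{1-a}$, this proves \eqref{maxf}.

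For \eqref{sqf}, multiply $\Delta|u|^2\ge2|\nabla u|^2-2\beta|u|$ by $\zeta=\delta r^{1-a}$ and apply Green's formula. Here $|\Delta\zeta|\le Cr^{-a}$, while $\zeta=0$ and $\partial_\nu\zeta=-r^{1-a}$ on $\Gamma$.
\end{proof}

The next lemma is the identity for inner variations. Nonconstant boundary data produce in it a cubic term $|u||dy|^2$, which $E$ does not control. We remove it by a cutoff depending on $\delta|dy|$.

\begin{lemma}\label{L:poh}
Let $X$ be a smooth vector field on $\Omega\setminus\{x_0\}$ with $|\nabla^jX|\le Cr^{1-a-j}$ for $j=0,1,2$. Then $I_\Omega(X)+I_\Gamma(X)=\Rem$, where
\begin{align*}
I_\Omega(X)&=\int_\Omega-\tfrac12|u|^2\dv X+2\ip{u}{\nabla dy(e_i,\nabla_{e_i}X)}+\ip{u}{dy(\Delta X)},\\
I_\Gamma(X)&=\int_\Gamma\big(\tfrac12|u|^2+\ip{\nabla_\nu u}{w}\big)\ip X\nu-\ip{u}{\nabla dy(\nu,X)}-\ip uw\ip{\nabla_\nu X}{\nu}.
\end{align*}
\end{lemma}
\begin{proof}
{\em 1. The identity.} The Weitzenb\"ock formula gives
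\[
L_y\big(dy(X)\big)=\nabla_Xu+2\nabla dy(e_i,\nabla_{e_i}X)+dy(\Delta X+\operatorname{Ric}X).
\]
We insert this in Green's formula
\[
\int_\Omega\ip{u}{L_y(dy(X))}+\int_\Gamma\ip{\nabla_\nu u}{dy(X)}-\ip{u}{\nabla_\nu(dy(X))}=\int_\Omega\ip{h}{dy(X)}
\]
and integrate $\ip u{\nabla_Xu}$ by parts. By \eqref{negl}, the terms containing $h$, $\operatorname{Ric}$, or $dy_0(\nabla_\nu X)$ are of type $\Rem$. So it remains to prove that
\[
\sigma:=\int_\Gamma\ip{\nabla_\nu u}{dy_0(X)}=\Rem .
\]

{\em 2. The cutoff.} The field $Y=\Pi(y)dy_0(X)$ equals $dy_0(X)$ on $\Gamma$ and satisfies
\begin{gather*}
|Y|\le Cr^{1-a},\qquad|\nabla Y|\le C\big(r^{-a}+r^{1-a}|dy|\big),\\
|\Delta Y|\le C\big(r^{-a-1}+r^{1-a}m+r^{1-a}|dy|^2\big).
\end{gather*}
Let $\eta=\chi(\delta^2|dy|^2)$, where $\chi$ is smooth, $\chi=1$ on $[0,1]$, and $\chi=0$ on $[4,\infty)$. Then $\eta=1$ on $\Gamma$, and $\eta$ vanishes outside $\Omega_1=\{\delta|dy|\le2\}$. Its gradient vanishes outside $\Omega_2=\{1\le\delta|dy|\le2\}$, and $|\nabla\eta|\le C(\delta|\nabla dy|+|dy|)$. By the divergence theorem,
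\[
\sigma=\int_\Gamma\ip u{\nabla_\nu Y}+\int_\Omega\eta\big(\ip{\Delta u}Y-\ip u{\Delta Y}\big)+\ip{\nabla_{\nabla\eta}u}Y-\ip u{\nabla_{\nabla\eta}Y}.
\]
We have $|\Delta u|\le\beta+C|u||dy|^2$. Also, $\int_\Omega r^{1-a}\delta|\nabla u||\nabla dy|=\Rem$ by \eqref{sqf} and \eqref{negl}. Therefore
\begin{equation}\label{two}
|\sigma|\le\Rem+C\int_{\Omega_1}r^{1-a}|u||dy|^2+C\int_{\Omega_2}r^{1-a}|\nabla u||dy| .
\end{equation}

{\em 3. The remaining integrals.} In the collar, put
\[
k(x',t)=|dy(x',0)|,\qquad H(x',t)=\frac1t\int_0^t|\nabla dy(x',s)|\,{\rm d}s .
\]
Outside the collar, put $k=0$ and $H=|dy|/\delta$. As $r$ is nondecreasing along normal segments, Hardy's inequality gives
\begin{equation}\label{Hardy}
|dy|\le k+\delta H,\qquad\|H\|_{L^2(\Omega)}\le C,\qquad\int_\Omega r^{1-a}H^2\le C\int_\Omega r^{1-a}m^2=\Rem .
\end{equation}
At the points of $\Omega_1$ where $|dy|\le2\delta H$, we have $|dy|^2\le4H$. These points contribute to \eqref{two} at most $C\int_\Omega r^{1-a}(|u|+\delta|\nabla u|)H$, which is of type $\Rem$ by \eqref{sqf} and \eqref{Hardy}.

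The other points of $\Omega_1$ lie in the collar and satisfy $|dy|\le2\min\{k,1/\delta\}$. Those in $\Omega_2$ also satisfy $\delta\ge1/(2k)$. Now
\[
\int_0^\infty\min\{k,1/t\}^2\,{\rm d}t=2k,\qquad\int_{1/(2k)}^\infty t^{-3}\,{\rm d}t=2k^2 .
\]
Hence their contribution is at most
\[
C\int_\Gamma r^{1-a}u^*k+C\Big(\int_\Omega\delta r^{1-a}|\nabla u|^2\Big)^{1/2}\Big(\int_\Gamma r^{1-a}k^2\Big)^{1/2}.
\]
By Lemma \ref{L:max}, this is bounded by $C\big(E\int_\Gamma r^{1-a}|dy|^2\big)^{1/2}=\Rem$.
\end{proof}

We also need the corresponding identity for the Dirichlet energy,
\begin{multline}\label{stress}
\int_\Omega\ip u{dy(X)}=\int_\Omega\tfrac12|dy|^2\dv X-\ip{dy_i}{dy(\nabla_{e_i}X)}\\
+\int_\Gamma\ip{\partial_\nu y}{dy(X)}-\tfrac12|dy|^2\ip X\nu ,
\end{multline}
which is a direct consequence of the divergence theorem. We set $W=dy(Z)$, so that $|W|\le Cr^2m$ and $|\nabla W|\le Crm$. We define
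\begin{align*}
E_1&=\int_\Omega\big(r^{-a-2}|\nabla W|^2+r^{-a-4}|W|^2\big),\\
E_2&=\int_\Omega\delta\,r^{-a-3}|dy|^2+\int_\Gamma\big(r^{1-a}|u|^2+r^{-a-1}|dy|^2\big).
\end{align*}
Both quantities are bounded by $CE$. In the next two proofs, all errors arising from the remainders in \eqref{bdry} and \eqref{geom} are bounded by the integrals in \eqref{negl}.

\begin{lemma}\label{L:rad}
The inequality $E_1\le C\varepsilon E+\Rem$ holds.
\end{lemma}
\begin{proof}
We apply Lemma \ref{L:poh} to $X=r^{-a}Z$. Since $n-a=4-\varepsilon$, \eqref{geom} gives
\begin{align*}
\nabla_eX&=r^{-a}e-ar^{-a-2}\ip eZ Z+O(r^{1-a})\quad(|e|=1),\\
\dv X&=(4-\varepsilon)r^{-a}+O(r^{1-a}),\qquad\dv_\Gamma X=(3-\varepsilon)r^{-a}+O(r^{1-a}),\\
\Delta X&=-a(4-\varepsilon)r^{-a-2}Z+O(r^{-a}).
\end{align*}
The field $X$ is tangent to $\Gamma$. Using $u=-\lambda w$, \eqref{bdry}, and $\lambda|w|^2=|u||w|$, we find
\[
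I_\Gamma(X)=\lambda\int_\Gamma\big(\ip w{\nabla_Xw}+r^{-a}|w|^2\big)+\Rem=-\frac{1-\varepsilon}2\,\lambda\int_\Gamma r^{-a}|w|^2+\Rem\le\Rem .
\]
Since $\nabla dy(Z,Z)=\nabla_ZW-W+O(r^2|dy|)$, we also have
\[
I_\Omega(X)=\frac\varepsilon2\int_\Omega r^{-a}|u|^2-a\int_\Omega r^{-a-2}\ip u{2\nabla_ZW+(2-\varepsilon)W}+\Rem .
\]
Consequently,
\begin{equation}\label{r1}
\int_\Omega r^{-a-2}\ip u{2\nabla_ZW+(2-\varepsilon)W}\le C\varepsilon E+\Rem .
\end{equation}

We bound the two terms on the left from below. On $\Gamma$ we have $W=dy_0(Z)$, so $W$ and $\nabla_ZW$ are $O(r)$ there. Thus \eqref{stress} with the field $r^{-a-2}Z$ yields
\begin{equation}\label{r2}
\int_\Omega r^{-a-2}\ip uW=(a+2)\int_\Omega r^{-a-4}|W|^2-\frac\varepsilon2\int_\Omega r^{-a-2}|dy|^2+\Rem .
\end{equation}
Next, consider the vector field $\xi=\ip{dy_i}{\nabla_ZW}e_i-\ip{dy}{\nabla W}Z$. In its divergence, the second derivatives of $W$ form a commutator. Using $\nabla dy(Z,e_i)=\nabla_{e_i}W-dy_i+O(r|dy|)$, we get
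\[
\dv\xi=\ip u{\nabla_ZW}+\ip{R(dy_i,W)W}{dy_i}-|\nabla W|^2-(n-2)\ip{dy}{\nabla W}+O(r^3m^2).
\]
The curvature term is nonpositive by {\bfseries (A2)}. On the other hand, $\ip\xi\nu=O(r|dy|)$ on $\Gamma$, and integration by parts gives
\begin{align*}
\int_\Omega r^{-a-2}\dv\xi&=(a+2)\int_\Omega\big(r^{-a-4}\ip W{\nabla_ZW}-r^{-a-2}\ip{dy}{\nabla W}\big)+\Rem,\\
\int_\Omega r^{-a-4}\ip W{\nabla_ZW}&=\frac\varepsilon2\int_\Omega r^{-a-4}|W|^2+\Rem .
\end{align*}
As $(n-2)-(a+2)=-\varepsilon$, we conclude that
\begin{equation}\label{r3}
\int_\Omega r^{-a-2}\ip u{\nabla_ZW}\ge\int_\Omega r^{-a-2}\big(|\nabla W|^2-\varepsilon\ip{dy}{\nabla W}\big)+\Rem .
\end{equation}
The claim follows from \eqref{r1}--\eqref{r3}.
\end{proof}

\begin{lemma}\label{L:nor}
The inequality $E_2\le C(E_1E)^{1/2}+\Rem$ holds.
\end{lemma}
\begin{proof}
This time we take $X=\psi\nabla\delta$ with $\psi=r^{1-a}$, and we put $U=dy(\nabla\delta)$. By \eqref{geom},
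\begin{align*}
\nabla_eX&=-(a-1)r^{-a-1}\ip eZ\nabla\delta+O(r^{1-a})\quad(|e|=1),\\
\dv X&=-(a-1)\delta\,r^{-a-1}+O(r^{1-a}),\\
\Delta\psi&=-(a-1)(3-\varepsilon)r^{-a-1}+O(r^{-a}),\qquad\Delta X=(\Delta\psi)\nabla\delta+O(r^{-a}).
\end{align*}
Moreover, $\nabla dy(Z,\nabla\delta)=\nabla_{\nabla\delta}W-U+O(r|dy|)$. Hence
\[
I_\Omega(X)=(a-1)\int_\Omega r^{-a-1}\Big(\frac\delta2|u|^2-2\ip u{\nabla_{\nabla\delta}W}-(1-\varepsilon)\ip uU\Big)+\Rem .
\]
On $\Gamma$ we have $\nabla\delta=-\nu$ and $|dy|^2=|\partial_\nu y|^2+O(1)$. So \eqref{stress} with the field $r^{-a-1}\nabla\delta$ gives
\[
\int_\Omega r^{-a-1}\ip uU=(a+1)\int_\Omega r^{-a-3}\Big(\ip WU-\frac\delta2|dy|^2\Big)-\frac12\int_\Gamma r^{-a-1}|dy|^2+\Rem .
\]
The integrals containing $W$ are bounded by $C(E_1E)^{1/2}$. Since $(a-1)(1-\varepsilon)\ge\frac12$, we obtain
\begin{equation}\label{n1}
I_\Omega(X)\ge\frac14\int_\Omega\delta\,r^{-a-3}|dy|^2+\frac14\int_\Gamma r^{-a-1}|dy|^2-C(E_1E)^{1/2}+\Rem .
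\end{equation}

On $\Gamma$ we have $X=-\psi\nu$ and $\nabla_\nu X=0$. With \eqref{bdry} and $w=-u/\lambda$, it follows that
\begin{equation}\label{n2}
I_\Gamma(X)=\frac12\int_\Gamma r^{1-a}|u|^2+\frac1{2\lambda}\int_\Gamma\psi\,\partial_\nu|u|^2+\Rem .
\end{equation}
The leading term of $\Delta\psi$ is negative, so $\Delta\psi\le C$. Also, $\partial_\nu\psi=0$. Thus
\[
\int_\Gamma\psi\,\partial_\nu|u|^2=\int_\Omega\big(\psi\Delta|u|^2-|u|^2\Delta\psi\big)\ge-2\beta\int_\Omega\psi|u|-C\int_\Omega|u|^2=\Rem .
\]
As $\lambda\ge1$, the claim follows from \eqref{n1}, \eqref{n2}, and Lemma \ref{L:poh}.
\end{proof}

{\em Proof of Theorem \ref{T:unif}.}
{\em 1. Bound for $E$.} The divergence of $\delta\,r^{-a-2}|dy|^2\nabla\delta$ has integral zero. Since $\delta\le Cr$, this implies
\[
\int_\Omega r^{-a-2}|dy|^2\le C\int_\Omega\delta\,r^{-a-2}|dy|\,m+\Rem\le C(E_2E)^{1/2}+\Rem .
\]
By \eqref{maxf}, $\int_\Omega r^{-a}|u|^2\le C(1+E_2)$. From \eqref{wBoch} with $\psi=r^{-a}$ and Young's inequality,
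\[
\int_\Omega r^{-a}|\nabla dy|^2\le C\int_\Omega\big(r^{-a}|u|^2+r^{-a-2}|dy|^2\big)+\Rem .
\]
Altogether $E\le C(E_2E)^{1/2}+\Rem$, and so $E\le CE_2+\Rem$. Lemma \ref{L:nor} and Young's inequality now give $E\le CE_1+\Rem$. By Lemma \ref{L:rad},
\[
E\le C_1\varepsilon E+\Rem,
\]
where $C_1$ does not depend on $\varepsilon$. We fix $\varepsilon$ with $C_1\varepsilon\le\frac12$ and take $\kappa=\frac14$ in the definition of $\Rem$. Since $E$ is finite, we obtain $E\le C$ for all $\lambda\ge1$ and $x_0\in\Gamma$.

{\em 2. Pointwise bounds.} Let $\gamma=\varepsilon/2$. Given an interior point $x$, let $B$ be the ball with center $x$ and radius $s=c\,\delta(x)$. Here $c>0$ is fixed and so small that $B$ is a coordinate ball on which $\delta$ is comparable to $s$. We use $E\le C$ for a point $x_0\in\Gamma$ nearest to $x$. Then $r\le Cs$ on $B$, and
\[
s^{-n}\int_B|u|^2\le Cs^{2\gamma-4},\qquad s^{-n}\int_B|dy|^2\le Cs^{2\gamma-2}.
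\]
As $\Delta|u|\ge-\beta$, the first inequality yields $|u|\le C\delta^{\gamma-2}$. Let $S=\sup_\Omega\delta^{1-\gamma}|dy|$, which is finite. The local maximum principle \cite[Theorem 8.17]{GT}, applied to \eqref{Boch}, gives
\begin{align*}
|dy(x)|^2&\le C\Big[\Big(s^{-n}\int_B|dy|^4\Big)^{1/2}+s\sup_B|u||dy|+s^2\sup_B|u|^2\Big]\\
&\le C(1+S)s^{2\gamma-2}.
\end{align*}
Hence $S^2\le C(1+S)$, and \eqref{pointwise} is proved.
\endproof

\subsection{Existence of solutions}\label{S3.2}
We return to an arbitrary dimension $n\ge2$ and let $\lambda\to\infty$.

\begin{theorem}\label{T:lim}
For every $\beta\ge0$ and $\bar y\in\Yad$, the functional $J+\beta\Theta$ attains its minimum over $\Yad$ at some $y^\beta\in\Yad\cap\Y^p$ with the following property: if $\beta=0$ or $d(y^\beta,\bar y)=0$, then $y^\beta$ is smooth up to $\Gamma$ and solves \eqref{EL}.
\end{theorem}
\begin{proof}
{\em 1. Passage to the limit.} By \eqref{pointwise}, the maps $y_\lambda$ and their lifts are uniformly H\"older continuous. Interior estimates for the equations used in Theorem \ref{T:pen} bound $y_\lambda$ in $W^{4,p}_{\rm loc}(\Omega\setminus\Gamma)$. Along a sequence $\lambda\to\infty$, we therefore have $y_\lambda\to y$ uniformly and in $C^3_{\rm loc}(\Omega\setminus\Gamma)$. The limit is homotopic to $y_0$ relative to $\Gamma$ and obeys the bounds \eqref{pointwise}. Its tension field $u$ satisfies $L_yu=h:=-\beta\nabla_1d_1(y,\bar y)$ in the interior. By \eqref{min} and Fatou's lemma,
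\begin{equation}\label{inf}
J(y)+\beta\Theta(y)\le\inf_{\Yad}(J+\beta\Theta).
\end{equation}

{\em 2. The difference $v=y-y_0$ belongs to $H^2_0(\Omega,\R^\ell)$.} By \eqref{basic}, $w_\lambda\to0$ in $L^2(\Gamma)$. Passing to the weak limit in \eqref{Hardy}, we find $|dy|\le C+\delta H$ for some $H\in L^2(\Omega)$. Together with $|dy|\le C\delta^{\gamma-1}$, this gives $|dy|^2\le C(1+H)$. The second derivatives of $y$ in $\R^\ell$ are bounded by $|\nabla dy|+C|dy|^2$, so $v\in H^2\cap H_0^1$. For $0<t<\delta_0$, \eqref{Hardy} also yields
\begin{align*}
\|\partial_\delta(y_\lambda-y_0)(\cdot,t)\|_{L^1(\Gamma)}&\le\|w_\lambda\|_{L^1(\Gamma)}+C\int_{\{\delta<t\}}\big(1+|\nabla dy_\lambda|+|dy_\lambda|^2\big)\\
&\le\|w_\lambda\|_{L^1(\Gamma)}+C\sqrt t .
\end{align*}
Letting $\lambda\to\infty$ and then $t\to0$, we get $\partial_\nu v=0$.

{\em 3. The function $v$ belongs to $W_0^{2,p}(\Omega,\R^\ell)$.} In the rest of the proof, derivatives are taken componentwise. Put $F_2=A(y)(dy,dy)-\Delta y_0$, so that $\Delta v=u+F_2$. By \eqref{extr} with $\varphi=u$,
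\begin{equation}\label{bih}
\Delta^2v=\Delta F_2+\dv F_1+F_0+h
\end{equation}
in the interior. In other words, for all test functions $\psi$,
\[
\int_\Omega\Delta v\cdot\Delta\psi=\int_\Omega G\cdot\Big(\Delta\psi,-\frac{\nabla\psi}\delta,\frac\psi{\delta^2}\Big),\qquad G=\big(F_2,\ \delta F_1,\ \delta^2(F_0+h)\big).
\]
For $1<q<\infty$, the operator $\Delta^2:W_0^{2,q}\to W^{-2,q}$ is an isomorphism, and right-hand sides in $W^{j-4,q}$, $j\ge2$, give solutions in $W^{j,q}$; see \cite{ADN} and \cite[Chapter 2]{GGS}. By Hardy's inequalities, the solution operator $\mathcal S:G\mapsto v$ of the last equation is therefore bounded from $L^q$ to $W^{2,q}_0$. For the same reason, $\mathcal Dv=(\nabla^2v,\nabla v/\delta)$ defines a bounded operator from $W_0^{2,q}$ to $L^q$.

We have $|u|\le C(1+|\mathcal Dv|)$ and, by \eqref{pointwise}, $|\nabla v|^2\le C\delta^\gamma|\mathcal Dv|$. The bounds in \eqref{extr} and \eqref{pointwise} give $\delta|F_1|+\delta^2|F_0|\le C\delta^\gamma|u|$. Hence
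\[
|G|\le C\big(1+\delta^\gamma|\mathcal Dv|\big).
\]
Given $\delta_1>0$, define the matrix field $\mathcal B=G\otimes\mathcal Dv/|\mathcal Dv|^2$ on $\{\delta<\delta_1,\ \delta^\gamma|\mathcal Dv|>1\}$, and $\mathcal B=0$ elsewhere. Then $|\mathcal B|\le2C\delta_1^\gamma$. Moreover, $G_0=G-\mathcal B\mathcal Dv$ is bounded, because $y$ is $C^3$ in the interior. For small $\delta_1$, the affine map $\hat v\mapsto\mathcal S(G_0+\mathcal B\mathcal D\hat v)$ is a contraction both in $H_0^2$ and in $W_0^{2,p}$. The two fixed points coincide, and the first one is $v$. Thus $v\in W_0^{2,p}$ and $y\in\Yad\cap\Y^p$. By \eqref{inf}, $y^\beta:=y$ is a minimizer.

{\em 4. Smoothness.} If $\beta=0$ or $d(y,\bar y)=0$, then $h=0$. Since $p>n$, we have $F_2\in W^{1,p}$, $F_1\in L^p$, and $F_0\in L^{p/2}\subset W^{-1,p}$. So \eqref{bih} gives $y\in W^{3,p}$. If $y\in W^{j,p}$ with $j\ge3$, then the right-hand side of \eqref{bih} lies in $W^{j-3,p}$, and $y\in W^{j+1,p}$. Hence $y$ is smooth up to $\Gamma$. The equation $L_yu=0$ is \eqref{EL}.
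\end{proof}

For $\beta=0$, we obtain a smooth global solution of \eqref{P}. This proves the first part of Theorem \ref{T:main}.

\subsection{Local solutions are smooth}\label{S3.3}
We can now finish the proof.

{\em Proof of Theorem \ref{T:main}.} Let $\bar y$ be a local solution with radius $\varrho$, and use it in the definition of $\Theta$. Since $\Theta(\bar y)=0$, the maps of Theorem \ref{T:lim} satisfy
\begin{equation}\label{loc}
J(y^\beta)+\beta\Theta(y^\beta)\le J(\bar y).
\end{equation}
Hence $d(y^\beta,\bar y)\to0$ in measure as $\beta\to\infty$. By \eqref{loc} and \eqref{H1}, these functions are bounded in $H^1_0(\Omega)$, so they converge to zero in $L^2(\Omega)$. Fix $\beta>0$ with $\|d(y^\beta,\bar y)\|_{L^2(\Omega)}\le\varrho$. Then $J(\bar y)\le J(y^\beta)$, and \eqref{loc} forces $\Theta(y^\beta)=0$. Thus $d(y^\beta,\bar y)=0$, and by Theorem \ref{T:lim} the map $\bar y=y^\beta$ is smooth and solves \eqref{EL}.
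\endproof

In particular, the infimum of $J$ over $\Yad$ equals its minimum over the smooth maps satisfying \eqref{BC}.

\begin{remark}
By Lemma \ref{L:dist}, the harmonic map $y_H$ homotopic to $y_0$ relative to $\Gamma$ is unique. Unless $\partial_\nu y_0=\partial_\nu y_H$, the solutions given by Theorem \ref{T:main} are therefore biharmonic but not harmonic. Since homotopies can be lifted, a smooth minimizer among the smooth maps satisfying \eqref{BC} also exists if the target is any Riemannian covering of a manifold as in {\bfseries (A2)}, for instance hyperbolic space.
\end{remark}

\begin{remark}
The regularity statement fails without a condition on the curvature. Let $\Omega$ be the closed unit ball of $\R^n$, $n\ge3$, and let $N$ be the unit sphere of $\R^{n+1}$. The map $y(x)=(x/|x|,0)$ belongs to $H^1$, has zero tension field, and agrees near $\Gamma$ with a smooth map $y_0:\Omega\to N$. It is a discontinuous global solution of \eqref{P}.
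\end{remark}

\begin{thebibliography}{99}

\bibitem{ADN} S.~Agmon, A.~Douglis, and L.~Nirenberg, {\em Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. I}, Comm. Pure Appl. Math., 12 (1959), pp.~623--727.

\bibitem{Alt} S.~Altuntas, {\em Derivation of a boundary monotonicity inequality for variationally biharmonic maps}, arXiv:1711.03348.

\bibitem{CW} E.~Casas and D.~Wachsmuth, {\em A note on existence of solutions to control problems of semilinear partial differential equations}, SIAM J. Control Optim., 61 (2023), pp.~1095--1112.

\bibitem{CWY} S.-Y.~A. Chang, L.~Wang, and P.~C. Yang, {\em A regularity theory of biharmonic maps}, Comm. Pure Appl. Math., 52 (1999), pp.~1113--1137.

\bibitem{EL} J.~Eells and L.~Lemaire, {\em Selected Topics in Harmonic Maps}, CBMS Regional Conf. Ser. in Math. 50, AMS, Providence, 1983.

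\bibitem{ES} J.~Eells and J.~H. Sampson, {\em Harmonic mappings of Riemannian manifolds}, Amer. J. Math., 86 (1964), pp.~109--160.

\bibitem{GGS} F.~Gazzola, H.-C. Grunau, and G.~Sweers, {\em Polyharmonic Boundary Value Problems}, Lecture Notes in Math. 1991, Springer, Berlin, 2010.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, {\em Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{GLW} H.~Gong, T.~Lamm, and C.~Wang, {\em Boundary regularity of stationary biharmonic maps}, arXiv:1105.0384.

\bibitem{Ham} R.~S. Hamilton, {\em Harmonic Maps of Manifolds with Boundary}, Lecture Notes in Math. 471, Springer, Berlin, 1975.

\bibitem{HL} R.~Hardt and F.-H. Lin, {\em Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math., 40 (1987), pp.~555--588.

\bibitem{JK} W.~J\"ager and H.~Kaul, {\em Uniqueness and stability of harmonic maps and their Jacobi fields}, Manuscripta Math., 28 (1979), pp.~269--291.

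\bibitem{Jiang} G.~Y. Jiang, {\em 2-harmonic maps and their first and second variational formulas}, Chinese Ann. Math. Ser. A, 7 (1986), pp.~389--402.

\bibitem{Lamm} T.~Lamm, {\em Biharmonic map heat flow into manifolds of nonpositive curvature}, Calc. Var. Partial Differential Equations, 22 (2005), pp.~421--445.

\bibitem{LL} P.~Laurain and L.~Lin, {\em Energy convexity of intrinsic bi-harmonic maps and applications I: spherical target}, arXiv:1805.09428.

\bibitem{Maz} K.~Mazowiecka, {\em Boundary regularity for minimizing biharmonic maps}, arXiv:1804.04545.

\bibitem{Moser} R.~Moser, {\em A variational problem pertaining to biharmonic maps}, Comm. Partial Differential Equations, 33 (2008), pp.~1654--1689.

\bibitem{NUG} N.~Nakauchi, H.~Urakawa, and S.~Gudmundsson, {\em Biharmonic maps into a Riemannian manifold of non-positive curvature}, Geom. Dedicata, 169 (2014), pp.~263--272.

\bibitem{Sch} C.~Scheven, {\em An optimal partial regularity result for minimizers of an intrinsically defined second-order functional}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 26 (2009), pp.~1585--1605.

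\bibitem{SY} R.~Schoen and S.-T. Yau, {\em Compact group actions and the topology of manifolds with non-positive curvature}, Topology, 18 (1979), pp.~361--380.

\bibitem{Stein} E.~M. Stein, {\em Harmonic Analysis}, Princeton University Press, Princeton, 1993.

\end{thebibliography}

\end{document}
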